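\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Ao}{\mathring A}
\newcommand{\At}{\widetilde A}
\newcommand{\av}[1]{\langle #1\rangle}

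\title{Fixed energy universality for many-body random Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Wigner-Dyson statistics at fixed energy for $N\times N$ Gaussian matrices $\sum_j g_jA_j$ which may depend on as few as $N^\varepsilon$ random couplings, under explicit norm conditions on the deterministic matrices $A_j$. The result applies to the Sachdev-Ye-Kitaev model and to quantum spin glasses when the order of the interaction is proportional to the number of particles. It also applies to two-body interactions on a star graph with large local dimension. The proof is a renormalization of the covariance of the matrix, compressed to shrinking spectral windows.
\end{abstract}

\tableofcontents

\section{Introduction}

Wigner proposed random matrices as a model for the energy levels of heavy nuclei, that is, of interacting many-body systems. The mathematical form of his prediction, the Wigner-Dyson-Mehta conjecture, concerns matrices with independent entries. It was proved in the Hermitian case in \cite{EPRSY,TV}, and after an energy average in the symmetric case in \cite{ESY}. Bourgade, Erd\H os, Yau and Yin \cite{BEYY} completed the picture by proving universality at fixed energy in both classes; see also \cite{LSY}.

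Universality has since been extended to correlated mean-field matrices \cite{EKS}, band matrices \cite{YY,DYYY}, regular graphs of fixed degree \cite{HHW,OAI} and polynomials in Wigner matrices \cite{GHW}. In all these models a matrix of size $N$ is built from at least of order $N$ random variables.

A many-body Hamiltonian has the form $H=\sum_{j\le K}g_jA_j$, where the $A_j$ are fixed interaction terms and the number $K$ of couplings is typically much smaller than the dimension $N$. Such ensembles were introduced by French and Wong \cite{FW} and by Bohigas and Flores \cite{BF}, in order to test whether Wigner's prediction survives this loss of randomness. The best known example today is the Sachdev-Ye-Kitaev (SYK) model. Its Wigner-Dyson statistics are supported by numerical work \cite{YLX,GV,Cot} and by a field theoretic derivation \cite{AB}.

The rigorous results that we know of concern much larger scales than the level spacing. The density of states of quantum spin glasses and of the SYK model was found in \cite{ES,FTW}. The spectral form factor of certain driven chains was computed in \cite{BKP}, at fixed time and in the limit of infinite volume. For general Gaussian matrices, Bandeira, Boedihardjo and van Handel \cite{BBvH} compare the spectrum with that of a free model when the covariance matrix of the entries has small norm. In our normalization this condition forces $K\gg N$.

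There are two basic difficulties when $K\ll N$. First, local laws are usually proved by showing that the self-energy $\sum_jA_jG(z)A_j$ is close to a deterministic matrix, where $G(z)=(H-z)^{-1}$. If the $A_j$ are multiples of unitaries, this matrix has norm at least $\|\Im G\|/K$, which is large on scales far above the level spacing. Second, there is no rigidity. The fluctuation of $\sum_j g_j^2$ alone moves a bulk eigenvalue by about $N/\sqrt K$ spacings.

In this paper we prove fixed energy universality for a general class of such Hamiltonians, in which $K$ may be an arbitrarily small power of $N$. The two main assumptions say that the interaction terms are far from commuting and that they have no approximate conserved quantity. We obtain GOE or GUE statistics for (1) the SYK model and (2) the quantum spin glass, when each term involves an arbitrarily small fixed fraction of the particles, and (3) any fixed number of large spins coupled to a central one by two-body interactions. To our knowledge, Wigner-Dyson statistics had not been proved for these models. The result does not cover the SYK model of fixed order, or nearest neighbour chains with more than three sites. In those models a positive fraction of the pairs of terms commute in a systematic way.

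The main idea is that the self-energy only has to be controlled after compression to the spectral window under study. We compress the whole covariance of $H$ to this window, and show that it stays close to the covariance of the GOE or GUE as the window shrinks. The dynamics that shrinks the window is the method of characteristics \cite{Pas,vSW}. It was applied to products of resolvents in \cite{CEH,YY}, and Lai and Yang \cite{LY} close it by operator norm bounds for band matrices. Our hierarchy of block matrices is inspired by the iterated noncommutative Khintchine inequality \cite{HP}, and the gap condition is that of a quantum expander \cite{Has}. To identify the limit we use the theorem of Bourgade and Huang \cite{BH} that loop equations characterize the sine processes. This is the only substantial result that we use without proof.

\medskip
{\it Convention.} We write $\tr=N^{-1}\Tr$. The operator and Hilbert-Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_\HS$, and $|X|=(X^*X)^{1/2}$. An event has overwhelming probability if its complement has probability $O(N^{-p})$ for every $p$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\varepsilon Y$ with overwhelming probability for every $\varepsilon>0$, uniformly in all parameters. The symbols $\lesssim$ and $\sim$ denote bounds up to constants.

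\section{Main result and sketch of the proof}

\subsection{The model and the result}

Let $A_1,\dots,A_K$ be deterministic Hermitian $N\times N$ matrices, let $g_1,\dots,g_K$ be independent standard real Gaussians, and put
\[
H=\sum_{j=1}^Kg_jA_j .
\]
For a matrix $X$ we set $S[X]=\sum_jA_jXA_j$. We denote by $T[X]$ the $K\times K$ block matrix whose block in row $j$ and column $i$ is $A_iXA_j$; note the order of the indices. We identify matrices with vectors in $\C^N\otimes\C^N$, so that $S=\sum_jA_j\otimes\bar A_j$.

\begin{definition}\label{def:model}
Fix $\fa,\kappa>0$. We call $H$ an admissible Hamiltonian of class $\beta\in\{1,2\}$ if the following conditions hold.
\begin{enumerate}[(i)]
\item Normalization: $\sum_jA_j^2=1$, and the Gram matrix $\Gamma=(\tr A_iA_j)_{i,j}$ satisfies $\|\Gamma\|\le (\kappa K)^{-1}$.
\item Noncommutativity: $\|T[1]\|\le N^{-\fa}$.
\item Spectral gap: $S\le1-\kappa$ on traceless matrices.
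\item Symmetry: if $\beta=1$, all $A_j$ are real. If $\beta=2$, then $\sum_jA_j\otimes A_j\le1-\kappa$.
\end{enumerate}
\end{definition}

Condition (iii) excludes a conserved quantity, and for $\beta=2$ condition (iv) excludes a time reversal symmetry. The norm in (ii) is of order one if the $A_j$ all commute or all anticommute. Since $\Tr\Gamma=1$, $\operatorname{rank}\Gamma\le N^2$ and $\|\Gamma\|\le\|T[1]\|$, we have
\begin{equation}\label{K}
N^\fa\le K\le \kappa^{-1}N^2 .
\end{equation}

Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$. Let $\varrho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ and $m(z)=\int\varrho(x)(x-z)^{-1}\rd x$. We denote by $\mathrm{Sine}_\beta$ the bulk limit of the GOE ($\beta=1$) or GUE ($\beta=2$), with intensity $1/\pi$.

\begin{theorem}[Universality at fixed energy]\label{thm:main}
Let $H=H_N$ be admissible of class $\beta$, and let $E=E_N$ satisfy $\kappa\le|E|\le2-\kappa$. As $N\to\infty$, the point process
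\[
\sum_{i=1}^N\delta_{N\pi\varrho(E)(\lambda_i-E)}
\]
converges in distribution to $\mathrm{Sine}_\beta$, and all its correlation functions converge vaguely. Moreover, for every $\varepsilon>0$ there is $c>0$ such that
\begin{equation}\label{locallaw}
\tr(H-E-\ii v)^{-1}-m(E+\ii v)\prec N^{-c},\qquad N^{-1+\varepsilon}\le v\le1 .
\end{equation}
\end{theorem}

The energy $E=0$ has to be excluded, because the chiral Gaussian ensembles are admissible. The following examples are checked in Appendix \ref{app}.

\begin{corollary}\label{cor}
Fix $0<\alpha<1/2$. The conclusions of Theorem \ref{thm:main} hold at every $0<|E|<2$ for the following models.
\begin{enumerate}[(a)]
\item The SYK model $H=\binom Lq^{-1/2}\sum_{i_1<\dots<i_q}g_{i_1\dots i_q}\psi_{i_1}\cdots\psi_{i_q}$ of $L\to\infty$ Majorana fermions with $\psi_i^2=1$, restricted to a parity sector, where $4\mid q$ and $\alpha L\le q\le(1-\alpha)L$. Here $\beta=1$ if $L\equiv0$ and $\beta=2$ if $L\equiv2,6 \pmod 8$.
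\item The quantum spin glass $H=K^{-1/2}\sum_Pg_PP$ on $L\to\infty$ qubits, where $P$ runs over the $K=3^k\binom Lk$ Pauli strings of weight $k\ge\alpha L$. Here $\beta=2$ if $k$ is odd, and $\beta=1$ if $k$ and $L$ are even.
\item The central spin model $H=L^{-1/2}\sum_{x=1}^Lh_{0x}$ on $(\C^d)^{\otimes(L+1)}$, where the $h_{0x}$ are independent normalized GUE matrices acting on the sites $0$ and $x$. Here $L$ is fixed, $d\to\infty$ and $\beta=2$.
\end{enumerate}
\end{corollary}

In each case $K\le N^\varepsilon$ for any given $\varepsilon$, provided that $q/L$, $k/L$ or $1/L$ is small enough.

\subsection{Sketch of the proof}

We realize the couplings as Brownian motions, and at time $t$ we examine the spectrum on the scale $\eta=1-t$.

\medskip\noindent{\it First step. Rescaling and centering.} We subtract from each $A_j$ its average over the spectral window, and let the window follow the resulting collective motion of the eigenvalues. We then multiply $A_j$ on both sides by $D^{1/2}$, where $D$ is comparable to $|G|$. The induction hypothesis is that the rescaled terms $a_j$ have nearly the covariance of the GOE or GUE. One step of the induction divides $\eta$ by a small power $R$ of $N$.

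\medskip\noindent{\it Second step. The self-energy.} It\^o's formula expresses the rescaled self-energy through longer and longer products of resolvents and matrices $a_j$. This hierarchy can be closed at a finite length. A long product either contains two small factors, or contains many consecutive applications of the covariance operator. By the induction hypothesis, the latter act like a trace.

\medskip\noindent{\it Third step. The covariance.} Let $B$ be the difference between the rescaled covariance and the Gaussian one. The trivial bound multiplies $\|B\|$ by $R$ at each step. However, the normalized Hilbert-Schmidt norm of $B$ is nearly conserved, so the large eigenvalues of $B$ span a thin subspace. On a thin subspace the resolvent does not grow, and this recovers the factor $R$.

\medskip\noindent{\it Fourth step. Loop equations.} When the window contains $N^\fc$ eigenvalues, the covariance is accurate enough to derive the microscopic loop equations by Gaussian integration by parts. A small dilation of $H$ cancels the collective motion and keeps the energy fixed.

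\medskip\noindent{\it Fifth step. The initial scale.} On Gaussian polynomials of degree $N^{c}$, condition (ii) makes $H$ the sum of an approximate isometry and its adjoint. Together with (iii) and (iv), this starts the induction.

\section{Renormalization}

\subsection{Rescaled variables}

Let $\xi(t)$ be a standard Brownian motion in $\R^K$ and $H_t=\sum_j\xi_j(t)A_j$. We use the following standard inequality, cf.\ \cite{Tro}. It shows in particular that $\sup_{t\le1}\|H_t\|\prec1$.

\begin{lemma}\label{lem:mart}
Let $M=\int\sum_kF_k\,\rd W_k$ on a time interval of length at most one, where the $W_k$ are independent Brownian motions and the $F_k$ are adapted rectangular matrices of size at most $N^C$. If
$\sup\big(\|\sum_kF_k^*F_k\|+\|\sum_kF_kF_k^*\|\big)\prec x^2$ for a deterministic $x$, then $\sup\|M\|\prec x$.
\end{lemma}

\begin{proof}
By Hermitian dilation and stopping, we may assume that $F_k=F_k^*$ and $\sum_kF_k^2\le N^\varepsilon x^2$. The second derivative of $\Tr e^M$ in the direction $F$ is at most $\Tr e^MF^2$. Hence $e^{-\theta^2N^\varepsilon x^2t/2}\Tr e^{\theta M}$ is a supermartingale. Apply the maximal inequality with $\theta=\pm N^{-\varepsilon/2}/x$.
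\end{proof}

Fix a small $\fc>0$ and set
\[
\delta=N^{-\fc},\qquad \eta_*=(N\delta)^{-1}.
\]
We consider times $t$ with $\eta=1-t\in[\eta_*,\delta^2]$, and write
\[
n=N\eta,\qquad \omega=n^{-1}+\delta^{1.4},\qquad\text{so that}\quad \delta^{1.4}\le\omega\le2\delta .
\]
Let $\cZ$ be a set of $O(\log N)$ pairs of points $E\pm\ii v$ with $N^{-1}\le v\le1$, which contains all such points with $v$ a power of two. Two points are {\it on the same side} if their imaginary parts have the same sign. For a real shift $y$ with $|y|\le 1$, and $\zeta\in\cZ$, define
\[
z_\zeta=\zeta+\eta\,m(\zeta),\qquad G_\zeta=(H_t-y-z_\zeta)^{-1},\qquad D=\sum_{\zeta\in\cZ,\ \Im\zeta>0}\Im G_\zeta .
\]
The subscript $0$ refers to the lowest point of $\cZ$ in the upper half-plane. We have $|\Im m(\zeta)|\sim1$ and $|\Im z_\zeta|\sim|\Im\zeta|+\eta$. Summing over the dyadic scales gives
\begin{equation}\label{D}
|G_\zeta|\prec D\prec|G_0|
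\end{equation}
as functions of $H_t$. We center the interaction terms by
\begin{equation}\label{alpha}
\Ao_j=A_j-\alpha_j,\qquad \alpha_j=\frac{\tr(A_j\Im G_0)}{\tr\Im G_0}.
\end{equation}
The rescaled variables are
\[
a_j=\eta^{1/2}D^{1/2}\Ao_jD^{1/2},\qquad u_\zeta=D^{-1/2}G_\zeta D^{-1/2},\qquad\gamma=\eta D,\qquad\tau=n^{-1}\Tr .
\]
For $c\in\C^K$ put $a(c)=\sum_jc_ja_j$. For a matrix $O$ put
\[
\|O\|_2^2=\tau(O^*O),\qquad \av O_{\zeta\zeta'}=\tau(Ou_\zeta\gamma u_{\zeta'}).
\]
For a family of matrices such as $a=(a_j)$, the squares $\|O\|_2^2$ and $|\av O_{\zeta\zeta'}|^2$ are summed over the family. Note that
\begin{equation}\label{unscaled}
\tau(\gamma u_\zeta)=\tr G_\zeta,\qquad \av\gamma_{\zeta\zeta'}=\eta\tr G_\zeta G_{\zeta'},\qquad \av{a_j}_{\zeta\zeta'}=\eta^{1/2}\tr\Ao_jG_\zeta G_{\zeta'} .
\end{equation}
The rescaled covariance and its components are
\begin{gather*}
\Phi[X]=\sum_ja_jXa_j,\qquad\Phi_*[X]=\tau(\gamma X)\gamma,\qquad\Phi^\circ=\Phi-\Phi_*,\\
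B[X]=\Phi^\circ[X]-(2-\beta)\,n^{-1}\gamma X^{\rm T}\gamma,\qquad \cC=\sum_ja_j\otimes a_j .
\end{gather*}
All of them are regarded as Hermitian operators on $\C^N\otimes\C^N$. Thus $B$ is the deviation from the rescaled covariance of the GOE or GUE. Finally, let
\[
\sV(u_\zeta)=\Phi[u_\zeta]-m(\zeta)\gamma,
\]
and let $\sT(u)$ be the block matrix with $a_iua_j$ in row $j$ and column $i$.

\begin{definition}
The pair $(t,y)$ is regular if the following bounds hold for all $\zeta,\zeta',\zeta''\in\cZ$.
\begin{enumerate}[{\rm(R1)}]
\item $\tr G_\zeta-m(\zeta)\prec\delta^{0.7}$, and $\av\gamma_{\zeta\zeta'}\prec\delta^{0.1}$ if $\zeta,\zeta'$ are on the same side.
\item $\|\sV(u_\zeta)\|+\|\sT(u_\zeta)\|\prec\delta^{0.2}$.
\item $\|B\|\prec\delta^{1.2}$, and $\|\cC\|\prec\delta^{0.8}$ if $\beta=2$.
\item $n^{-1}\|B\|_\HS\prec\omega^{1.8}$.
\item $\|a\|_2\prec1$ and $\av a_{\zeta\zeta'}\prec\omega^{0.95}$.
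\item $\|\Phi^\circ[u_\zeta]\|_2\prec\delta^{0.8}$ and $\av{\Phi^\circ[u_\zeta]}_{\zeta'\zeta''}\prec\delta^{0.9}$.
\end{enumerate}
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:ren}
If $\fc>0$ is small enough in terms of $\fa$, then $(1-\eta_*,0)$ is regular.
\end{theorem}

It follows from two propositions. The first one is proved in Section \ref{sec:macro}.

\begin{proposition}\label{prop:init}
If $\fc$ is small enough, then $(1-\delta^2,y)$ is regular, uniformly for $|y|\lesssim K^{-1/4}$.
\end{proposition}

\begin{proposition}\label{prop:step}
Let $R=(\delta^2/\eta_*)^{1/k_*}$, where the integer $k_*$ is large enough in terms of $\fc$. Suppose that $(t,y)$ is regular, $|y|\le 1/2$ and $\eta/R\ge\eta_*$. Then $(t',y')$ is regular, where
\[
t'=1-\eta/R,\qquad y'=y+\alpha\cdot(\xi(t')-\xi(t)).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ren}]
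We show by induction on $k\le k_*$ that $(1-\delta^2R^{-k},y)$ is regular for all $|y|\le(k_*-k)K^{-1/4}$. By (R1) and the bound on $\Gamma$,
\begin{equation}\label{alphabound}
|\alpha|^2\prec K^{-1}\tr(\Im G_0)^2\prec(K\eta)^{-1}.
\end{equation}
Hence $y'-y\prec K^{-1/2}$. The map $y\mapsto y'$ and all quantities in (R1)--(R6) are $N^C$-Lipschitz in $y$ with overwhelming probability. By a union bound over a fine grid, the conclusion of Proposition \ref{prop:step} and the bound on $y'-y$ hold simultaneously for all $y$ in the $k$-th interval. By the intermediate value theorem, the points $y'$ cover the next interval.
\end{proof}

The rest of this section proves Proposition \ref{prop:step}.

\subsection{Static estimates}

\begin{lemma}\label{lem:static}
Assume (R1)--(R4), with any real vector $\alpha$ in the definition of $\Ao_j$. Then $\|\gamma\|$, $\tau(\gamma)$, $\|u_\zeta\|$ and $\|\Phi[1]\|$ are $O_\prec(1)$, and
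\begin{equation}\label{static}
\|\Phi^\circ\|\prec\delta,\qquad\|a(c)\|\prec\delta^{1/2}|c|,\qquad\|a(c)\|_2\prec\omega^{0.9}|c|,
\end{equation}
simultaneously for all $c$. Equivalently, the last two bounds say that for all $X$,
\begin{equation}\label{dual}
\sum_j|\Tr a_jX|^2\prec\delta\,(\Tr|X|)^2,\qquad\sum_j|\tau(a_jX)|^2\prec\omega^{1.8}\|X\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first three bounds follow from \eqref{D} and (R1). Since $\sum_{\Im\zeta>0}\Im u_\zeta=1$, (R2) gives
\begin{equation}\label{Phi1}
\Big\|\Phi[1]-\gamma\sum_{\Im\zeta>0}\Im m(\zeta)\Big\|\prec\delta^{0.2}.
\end{equation}
The bound on $\Phi^\circ$ follows from (R3) and $n^{-1}\le\delta$. For unit vectors $x,x'$ we have
\[
\sum_j|\langle x,a_jx'\rangle|^2=\langle x,\Phi[x'x'^*]x\rangle\le\|\Phi^\circ\|+\|\gamma\|^2/n\prec\delta,
\]
which gives the first bound in \eqref{dual}. For the second one, we use (R4) and
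\[
\sum_j|\Tr a_jX|^2=\Tr\big(\Phi\,(X\otimes\bar X)\big)\le\big(\|B\|_\HS+2n^{-1}\|\gamma\|^2\big)\|X\|_\HS^2. \qedhere
\]
\end{proof}

\begin{lemma}[Recentering]\label{lem:center}
Suppose that (R1)--(R6) hold with some real vector $\alpha$, except that for $\zeta,\zeta'$ on opposite sides we only know $\av a_{\zeta\zeta'}\prec\delta^{-0.01}\omega^{0.95}$. Then they hold with the choice \eqref{alpha}.
\end{lemma}

\begin{proof}
Passing to \eqref{alpha} replaces $a_j$ by $a_j-b_j\gamma$, where $b_j=\tau(a_ju_0\gamma u_0^*)/\tau(\gamma u_0\gamma u_0^*)$. The denominator is $\eta\tr|G_0|^2\sim1$. Therefore $|b|\prec\delta^{-0.01}\omega^{0.95}\lesssim\delta^{0.94}$.

The quantities in (R2) and (R6), as well as $\|\cC\|$ and $\|a\|_2$, change by $O_\prec(|b|)$. The operator $B$ changes by
\[
-a(b)\otimes\bar\gamma-\gamma\otimes\overline{a(b)}+|b|^2\gamma\otimes\bar\gamma .
\]
By \eqref{static}, this contributes $\delta^{1/2}|b|+|b|^2$ to (R3) and $\omega^{0.9}|b|+|b|^2$ to (R4). All these errors are within the required bounds.

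For $\zeta,\zeta'$ on the same side, $\av a_{\zeta\zeta'}$ changes by $b\av\gamma_{\zeta\zeta'}\prec\omega^{0.95}$. For $\Im\zeta>0>\Im\zeta'$ we use
\[
(z_\zeta-z_{\zeta'})G_\zeta G_{\zeta'}=(z_\zeta-z_0)G_\zeta G_0+2\ii\Im G_0+(\bar z_0-z_{\zeta'})G_0^*G_{\zeta'} .
\]
After recentering, $\tr\Ao_j\Im G_0=0$. Moreover $|z_\zeta-z_0|+|\bar z_0-z_{\zeta'}|\lesssim|z_\zeta-z_{\zeta'}|$. By \eqref{unscaled}, the bound for opposite sides thus follows from the bound for the same side.
\end{proof}

\subsection{The dynamics in one step}

From now on $(t,y)$ is regular. We freeze $\eta,n,\omega,\alpha,D,\gamma,a_j,\tau$, and hence $\Phi,B,\cC$, at their values at time $t$. Only the resolvents evolve. For $0\le\sigma\le1-R^{-1}$, let $G_\zeta(\sigma)$ be the resolvent at time $t+\sigma\eta$ with shift $y+\alpha\cdot(\xi(t+\sigma\eta)-\xi(t))$. Put $u_\zeta(\sigma)=D^{-1/2}G_\zeta(\sigma)D^{-1/2}$. In terms of the Brownian motion $W(\sigma)=\eta^{-1/2}(\xi(t+\sigma\eta)-\xi(t))$,
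\begin{equation}\label{inverse}
u_\zeta(\sigma)^{-1}=u_\zeta(0)^{-1}+a(W(\sigma))+\sigma m(\zeta)\gamma .
\end{equation}
By It\^o's formula, each $u=u_\zeta(\sigma)$ satisfies
\begin{equation}\label{sde}
\rd u=-\sum_kua_ku\,\rd W_k+u\sV(u)u\,\rd\sigma .
\end{equation}
Below, the letter $u$ stands for any of the matrices $u_\zeta(\sigma)$, possibly a different one at each occurrence. This family is closed under adjoints.

Factors $R^C$ will appear, with finitely many exponents $C$ that depend only on $\fc$. We choose $k_*$ so large that
\begin{equation}\label{R}
R^C\le\delta^{-0.01}
\end{equation}
for all of them.

\begin{lemma}\label{lem:u}
Uniformly in $\sigma$, we have $\|u(\sigma)\|\prec R$ and $\|u(\sigma)-u(0)\|_2\prec R$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$. First let $|\Im\zeta|\ge N^\varepsilon\eta$, and put $h=|u_\zeta(0)|^{1/2}$. Then $\|h\gamma h\|=\eta\|G_\zeta\|\le N^{-\varepsilon}$. By \eqref{Phi1},
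\[
\Big\|\sum_k(ha_kh)^2\Big\|\prec\|h\Phi[1]h\|\prec N^{-\varepsilon}+\delta^{0.2}.
\]
By Lemma \ref{lem:mart}, $\|h(a(W)+\sigma m(\zeta)\gamma)h\|\le1/2$ for all $\sigma$, with overwhelming probability. Since $hu_\zeta(0)^{-1}h$ is unitary, \eqref{inverse} gives $\|u_\zeta(\sigma)\|\le2\|h\|^2\prec1$.

For the other $\zeta$, choose $\zeta_1\in\cZ$ with $N^\varepsilon\eta\le\Im\zeta_1\le2N^\varepsilon\eta$. The resolvent identity gives
$|G_\zeta(\sigma)-G_{\zeta_1}(\sigma)|\lesssim N^\varepsilon R\Im G_{\zeta_1}(\sigma)$. Hence $\|u_\zeta(\sigma)\|\prec N^\varepsilon R$, which proves the first claim.

The second claim follows from $u(\sigma)-u(0)=-u(\sigma)(a(W)+\sigma m(\zeta)\gamma)u(0)$, since $\|a(W)\|_2\prec1$ by (R5).
\end{proof}

In particular, by \eqref{static},
\begin{equation}\label{increment}
\|\Phi^\circ[u(\sigma)]-\Phi^\circ[u(0)]\|_2\prec R\delta .
\end{equation}
We stop the process as soon as one of the bounds
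\begin{equation}\label{stop}
\|\sV(u)\|+\|\sT(u)\|<\delta^{0.15},\qquad|\tau(\gamma u_\zeta)-m(\zeta)|<\delta^{0.6},\qquad|\av\gamma_{\zeta\zeta'}|<\delta^{0.05}\ \ \text{(same side)}
\end{equation}
fails. The estimates of the next two subsections are uniform in $\sigma$ up to this stopping time.

\subsection{Evolution of traces}

Put $d=d(\sigma)=\sum_{\Im\zeta>0}\Im u_\zeta(\sigma)$, so that $d(0)=1$.

\begin{lemma}\label{lem:obs}
Let $O$ be a matrix, or a family of matrices, which is determined at $\sigma=0$ and satisfies $\|O\|_2\prec x$ and $\av O_{\zeta\zeta'}(0)\prec x'$. Let $\Lambda=1$ if $\zeta,\zeta'$ are on the same side, and $\Lambda=R$ otherwise. Then
\begin{equation}\label{mean}
\av O_{\zeta\zeta'}(\sigma)\prec\Lambda\,(x'+\delta^{0.14}x),\qquad \av a_{\zeta\zeta'}(\sigma)\prec\Lambda\,\omega^{0.95}.
\end{equation}
If $\av O_{\zeta\zeta'}(\sigma)\prec x''$ for all $\zeta,\zeta'$ and $\sigma$, then
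\begin{equation}\label{square}
\|d^{1/2}Od^{1/2}\|_2\prec x+x''.
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u_\zeta$ and $u'=u_{\zeta'}$. The drift of $u\gamma u'$ is
\[
u\sV(u)u\gamma u'+u\gamma u'\sV(u')u'+u\Phi[u\gamma u']u'=\av\gamma_{\zeta\zeta'}\,u\gamma u'+Z,\qquad\|Z\|_2\prec R^C\delta^{0.15}.
\]
Here we split $\Phi=\Phi_*+\Phi^\circ$ and used $\|\gamma\|_2\prec1$. On the same side, $|\av\gamma_{\zeta\zeta'}|\le1$. In general, the identity $\tr|G_\zeta|^2=\Im\tr G_\zeta/\Im z_\zeta$ and \eqref{stop} give
\[
|\av\gamma_{\zeta\zeta'}|\le\frac{1+C\delta^{0.6}}{1-\sigma}.
\]
In both cases $\exp\int|\av\gamma_{\zeta\zeta'}|\,\rd\sigma\lesssim\Lambda$.

The term $\tau(OZ)$ is $O_\prec(R^C\delta^{0.15}x)$. The martingale part of $\av O$ is $O_\prec(R^C\omega^{0.9}x)$ by \eqref{dual}. Gronwall's inequality gives the first bound in \eqref{mean}.

For $O=a$ both errors can be improved. By \eqref{dual}, the vector $\tau(aZ)$ has norm $O_\prec(R^C\delta^{0.15}\omega^{0.9})$. The quadratic variation consists of terms
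\[
\sum_{j,k}|\tau(a_jXa_kY)|^2=n^{-2}\Tr\big(\Phi(X\otimes\bar X)\Phi(Y\otimes\bar Y)\big)\prec R^Cn^{-2}\|\Phi\|_\HS^2\prec R^C\omega^2,
\]
where we used (R4) and $\|\Phi-B\|_\HS\prec1$. Since $\delta^{0.07}\le\omega^{0.05}\lesssim\delta^{0.05}$, both errors are $O_\prec(\omega^{0.95})$. This proves the second bound.

The square of the left side of \eqref{square} is a combination of $O(\log^2N)$ terms $\tau(O^*uOu')$, each initially $O_\prec(x^2)$. Their drift consists of terms containing $\sV$ and of $\tau(u'O^*u\,\Phi[uOu'])$. The part $\Phi_*$ gives $\tau(O^*u\gamma u')\tau(Ou'\gamma u)\prec x''^2$. The terms with $\sV$ and $\Phi^\circ$ are $O_\prec(R^C\delta^{0.15}x^2)$. So is the martingale, by the first bound in \eqref{dual}.
\end{proof}

Taking $O=\gamma$ in \eqref{mean}, we get
\begin{equation}\label{nu}
\av\gamma_{\zeta\zeta'}(\sigma)\prec\delta^{0.1}\qquad\text{(same side)}.
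\end{equation}
Next, we have
\begin{equation}\label{Vsplit}
\sV(u_\zeta)=\Phi^\circ[u_\zeta]+\big(\tau(\gamma u_\zeta)-m(\zeta)\big)\gamma,\qquad\|\Phi^\circ[u_\zeta(\sigma)]\|_2\prec\delta^{0.8},
\end{equation}
by (R6) and \eqref{increment}. The drift of $\tau(\gamma u_\zeta)$ is therefore $\av\gamma_{\zeta\zeta}(\tau(\gamma u_\zeta)-m(\zeta))+O_\prec(R^C\delta^{0.8})$. Its martingale part is $O_\prec(R^C\omega^{0.9})$ by \eqref{dual}. It follows that
\begin{equation}\label{ell}
\tau(\gamma u_\zeta(\sigma))-m(\zeta)\prec\delta^{0.7},\qquad\|\sV(u)\|_2\prec\delta^{0.7}.
\end{equation}

\begin{lemma}\label{lem:HS}
We have $n^{-2}\Tr\big(B(d\otimes\bar d)B(d\otimes\bar d)\big)\prec\omega^{3.6}$.
\end{lemma}

\begin{proof}
It suffices to bound $F=n^{-2}\Tr\big(B(u_1\otimes\bar u_2)B(u_3\otimes\bar u_4)\big)$, where $u_1,\dots,u_4$ are any of the $u_\zeta(\sigma)$. Initially $F\prec\omega^{3.6}$ by (R4). The terms containing $\sV$ are $O_\prec(R^C\delta^{0.15}\omega^{3.6})$, and so is the martingale, by the first bound in \eqref{dual}.

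There remain six It\^o terms, one for each pair of the $u_i$. Regard $B$ as a vector in $(\C^N)^{\otimes4}$, on whose four legs the $u_i$ act. An It\^o term inserts an operator acting on two of the legs. Up to complex conjugation, this operator is $\Phi$ for the pairs $(1,2)$, $(3,4)$, $(1,3)$, $(2,4)$. For the pairs $(1,4)$, $(2,3)$ it is $\cC$, which equals $\Phi$ if $\beta=1$. The contributions of $\Phi^\circ$, and of $\cC$ when $\beta=2$, are $O_\prec(R^C\delta^{0.8}\omega^{3.6})$.

The operator $\Phi_*$ has rank one. Its contribution is at most $R^Cn^{-3}$ times the squared Hilbert-Schmidt norm of a contraction of the two legs of $B$ with a matrix $X=u\gamma u$. There are two cases.

For the pairs $(1,2)$ and $(3,4)$ the contraction is $B[X]$, and $\|B[X]\|_\HS\prec R^C\delta^{1.2}n^{1/2}$. The same bound holds for $(1,4)$ and $(2,3)$ when $\beta=1$, because $B$ is then invariant under partial transposition.

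For the pairs $(1,3)$ and $(2,4)$ the contraction is a partial trace. Up to conjugation, it equals $n\sum_j\tau(a_jX)\bar a_j$ plus a matrix of Hilbert-Schmidt norm $O_\prec(R^Cn^{-1/2})$, which comes from $\Phi-B$. By \eqref{static} and \eqref{mean}, its norm is $O_\prec\big(R^C(n^{3/2}\omega^{1.85}+n^{-1/2})\big)$.

Altogether, $\Phi_*$ contributes $R^C(\delta^{2.4}n^{-2}+\omega^{3.7}+n^{-4})$. This is $O(\omega^{3.6})$, because $n^{-1}\le\omega$ and $\delta^{2.24}\le\omega^{1.6}$.
\end{proof}

\subsection{Evolution of operator norms}

A {\it word} of length $\ell$ is a product
\[
a_{j_1}\,u\,a_{j_2}\,u\cdots u\,a_{j_\ell},
\]
possibly with a further $u$ at either end, in which each index occurs once or twice. Repeated indices are summed over. Each of the other indices is declared {\it incoming} or {\it outgoing}. We regard the word as a block matrix, with rows labelled by the outgoing indices and columns by the incoming ones.

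A factor $a_j$ has sign $+$ if $j$ is outgoing, or if the factor is the right member of a repeated pair. Otherwise it has sign $-$. A {\it peak} is a pair of consecutive factors $a_iua_j$ with signs $(-,+)$. If the two indices are different, the peak is a copy of $\sT(u)$. If they are the same, it is $\Phi[u]$, and {\it by convention we replace it by $\sV(u)$}.

We use two elementary properties of words.

\medskip\noindent{\it Factorization.} Cut a word into consecutive pieces, without cutting through a factor $\sV$. In each piece, declare an unrepeated index outgoing or incoming according to whether its sign is $+$ or $-$. Then the word is the product of the pieces, each tensored with an identity. So its norm is at most the product of their norms. A single factor $a_j$ has norm $\|\Phi[1]\|^{1/2}\prec1$.

\medskip\noindent{\it It\^o's formula.} Let $w$ have length $\ell$. By \eqref{sde}, its martingale coefficient $F_k$ is obtained by replacing one $u$ by $-ua_ku$. The norms $\|\sum_kF_k^*F_k\|^{1/2}$ and $\|\sum_kF_kF_k^*\|^{1/2}$ are thus bounded by sums of norms of words of length $\ell+1$, with $k$ outgoing and incoming respectively. The drift replaces one $u$ by $u\sV(u)u$, or two of them by $ua_ku$ with $k$ summed. With our convention, it is a sum of words of length $\ell+2$.

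\medskip
To close this hierarchy we need a bound on long words. For an operator $Y$ defined on $\C^N\otimes\mathcal K$, define its {\it thickness}
\[
\theta(Y)=\sup_{c\in\mathcal K,\ |c|=1}n^{-1/2}\|Y(1\otimes c)\|_\HS .
\]
Fix an integer $p$ with $\delta^p\le N^{-3}$.

\begin{lemma}\label{lem:damp}
Suppose that $\dim\mathcal K\lesssim N^2$, $\|Y\|\prec R^C$ and $\theta(Y)\prec\theta_0$, where $\theta_0\ge N^{-1}$. Let $w=ua_{j_1}\cdots ua_{j_p}$ act on the factor $\C^N$, with all indices outgoing. Then $\|Yw\|\prec R^C\theta_0^{1/2}$.
\end{lemma}

\begin{proof}
The matrix $(Yw)^*Yw$ is obtained from $Y^*Y$ by applying $p$ maps $X\mapsto(\Phi\otimes\mathrm{id})[u^*Xu]$. Write $\Phi=\Phi_*+\Phi^\circ$ in the successive maps, and stop expanding at the first occurrence of $\Phi_*$.

The term with $p$ factors $\Phi^\circ$ has norm $O_\prec(R^C\delta^p\|Y^*Y\|_\HS)$, which is $O_\prec(R^C/N)$.

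For the other terms, put $X_{cc'}=(1\otimes c)^*X(1\otimes c')$ for unit vectors $c,c'\in\mathcal K$. Then
\[
\|(\Phi_*\otimes\mathrm{id})[X]\|\le\|\gamma\|\,\|\gamma\|_2\sup_{c,c'}\|X_{cc'}\|_2 .
\]
For $X=Y^*Y$ the supremum is at most $\|Y\|\theta(Y)$, and the maps before $\Phi_*$ multiply it by $O_\prec(R^C)$. The maps after $\Phi_*$ are completely positive, so each of them multiplies the operator norm by at most $\|u\|^2\|\Phi[1]\|$.
\end{proof}

\begin{lemma}\label{lem:VT}
We have $\|\sV(u(\sigma))\|+\|\sT(u(\sigma))\|\prec\delta^{0.2}$.
\end{lemma}

\begin{proof}
Consider the words of length $\ell\ge2$ which begin, on the left, with a factor of sign $-$ and end with a factor of sign $+$. Let $e_\ell$ be their largest norm up to the stopping time. Every such word has a peak. So at $\sigma=0$, where $\|u\|\prec1$, its norm is $O_\prec(\delta^{0.2})$. It\^o's formula preserves this class of words. By Lemma \ref{lem:mart},
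\begin{equation}\label{hier}
e_{\ell+1}+e_{\ell+2}\prec\delta^{0.2}\quad\Longrightarrow\quad e_\ell\prec\delta^{0.2}.
\end{equation}
No power of $R$ is lost here. The claim is $e_2\prec\delta^{0.2}$, so it suffices to treat the lengths $4p+2$ and $4p+3$.

A word with two peaks is $O_\prec(R^C\delta^{0.3})$ by \eqref{stop}. In a word with one peak, all signs $-$ precede all signs $+$. Passing to the adjoint if necessary, we may assume that there are at least $2p+1$ signs $+$. Number these factors from the left, and let $a_i$ be the last factor of sign $-$. We find a piece $Yw$ as in Lemma \ref{lem:damp}, which starts at $a_i$ and has $\theta(Y)\prec\delta^{0.7}$.

(a) If $a_i$ is not paired with any of the first $p+1$ factors of sign $+$, take $Y=\sT(u)$. By \eqref{static},
\[
\theta(Y)^2=\sup_{|c|=1}\sum_j\|a(c)ua_j\|_2^2\prec R^C\omega^{1.8}.
\]

(b) If $a_i$ is paired with the first one, take $Y=\sV(u)$. Then $\theta(Y)\prec\delta^{0.7}$ by \eqref{ell}.

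(c) If $a_i$ is paired with the factor number $r+1$, where $1\le r\le p$, take $Y=\Phi[X]$. Here $X=ua_{j_1}u\cdots a_{j_r}u$ has only outgoing indices. As a family of matrices, it satisfies $\|X\|_2\prec R^C$ by (R5), and $|\tau(\gamma X)|\prec R^C\omega^{0.9}$ by \eqref{dual} applied to the index $j_1$. Hence $\theta(Y)\prec R^C(\delta+\omega^{0.9})$.

In each case $Y$ is followed by $p$ factors of sign $+$ whose indices do not occur in $Y$. By Lemma \ref{lem:damp} and factorization, the word is $O_\prec(R^C\delta^{0.35})$.
\end{proof}

By \eqref{nu}, \eqref{ell}, Lemma \ref{lem:VT} and continuity, with overwhelming probability the process is never stopped. All the preceding estimates therefore hold up to $\sigma=1-R^{-1}$.

\begin{lemma}\label{lem:thin}
Let $P$ be an orthogonal projection on $\C^N\otimes\C^N$ which is determined at $\sigma=0$ and has $\theta(P)\prec\delta^{0.05}$. Then $\|P(u(\sigma)\otimes1)P\|\prec1$.
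\end{lemma}

\begin{proof}
Consider $P(w\otimes1)P$ for all words $w$ of length $\ell\ge0$ that begin and end with a factor $u$. At $\sigma=0$ all these matrices are $O_\prec(1)$. As in \eqref{hier}, it suffices to bound them for $\ell=2p$ and $\ell=2p+1$.

If $w$ has a peak, then $\|w\|\prec R^C\delta^{0.2}$. Otherwise all signs $+$ precede all signs $-$. Passing to the adjoint if necessary, we may assume that the first $p$ signs are $+$. Lemma \ref{lem:damp} with $Y=P$ then gives the bound $R^C\delta^{0.025}\le1$.
\end{proof}

\begin{lemma}\label{lem:op}
Let $\mathbf d=(d\otimes\bar d)^{1/2}$ and $\mathbf d'=(d\otimes d)^{1/2}$. Then $\|\mathbf dB\mathbf d\|\prec R\delta^{1.2}$. If $\beta=2$, then also $\|\mathbf d'\cC\mathbf d'\|\prec R\delta^{0.8}$.
\end{lemma}

\begin{proof}
For a unit vector $c$, apply \eqref{static} to each coordinate of the second tensor factor. This gives
\[
n^{-1}\Big\|\sum_ja_j\otimes\bar a_jc\Big\|_\HS^2\prec\omega^{1.8}\sum_j|\bar a_jc|^2\prec\omega^{1.8}.
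\]
Since $\theta(\Phi-B)\prec n^{-1}$, we get $\theta(B)\prec\omega^{0.9}$. In the same way $\theta(\cC)\prec\omega^{0.9}$. We also have $\theta(B)\le n^{-1/2}\|B\|_\HS\prec n^{1/2}\omega^{1.8}$. Using the first bound for $n\ge\delta^{-1.4}$, and the second one for $\delta^{-1}\le n\le\delta^{-1.4}$, we obtain
\[
\theta(B)\prec\delta^{1.26}.
\]
Let $P$ be the spectral projection of $|B|$ on $[\delta^{1.2}/R,\infty)$. Then $\theta(P)\prec R\delta^{0.06}$, and $|B|\le\|B\|P+\delta^{1.2}/R$. Put $d_1=d\otimes1$. By Lemmas \ref{lem:u} and \ref{lem:thin},
\[
\|d_1^{1/2}Bd_1^{1/2}\|\le\|B\|\,\|Pd_1P\|+\delta^{1.2}\|d\|/R\prec\delta^{1.2}.
\]
The second tensor factor costs a further $\|d\|\prec R$. The proof for $\cC$ is the same, with the threshold $\delta^{0.8}/R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Let $\sigma=1-R^{-1}$. We use primes for the rescaled variables at $(t',y')$, keeping for the moment the old vector $\alpha$. The matrix $J=D'^{1/2}D^{-1/2}$ satisfies $J^*J=d$, and
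\[
a_j'=R^{-1/2}Ja_jJ^*,\qquad\gamma'=R^{-1}J\gamma J^*,\qquad J^*u'J=u(\sigma),\qquad\tau'=R\tau,\qquad\omega'\ge\omega .
\]
We check the six conditions.

(R1) follows from \eqref{ell} and \eqref{nu}, because $\av{\gamma'}'=R^{-1}\av\gamma$.

(R2) follows from Lemma \ref{lem:VT}. Indeed $\sV'(u')=R^{-1}J\sV(u)J^*$, similarly for $\sT$, and $\|J\|^2\prec R$.

(R3) and (R4) follow from Lemmas \ref{lem:op} and \ref{lem:HS}. Indeed $n'=n/R$ and $B'=R^{-1}(J\otimes\bar J)B(J\otimes\bar J)^*$, and similarly for $\cC$.

For (R5), we have $\|a'\|_2'=\|d^{1/2}ad^{1/2}\|_2\prec1$ by Lemma \ref{lem:obs}. Moreover $\av{a'}'=R^{-1/2}\av a$. This is $O_\prec(\omega^{0.95})$ on the same side and $O_\prec(R^{1/2}\omega^{0.95})$ on opposite sides.

For (R6), put $O=\Phi^\circ[u(0)]$ and $O'=\Phi'^\circ[u']=R^{-1}J\Phi^\circ[u(\sigma)]J^*$. Lemma \ref{lem:obs} gives $\av O\prec R\delta^{0.9}$ and $\|d^{1/2}Od^{1/2}\|_2\prec\delta^{0.8}$. By \eqref{increment},
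\[
\av{O'}'=R^{-1}\av O+O_\prec(R^C\delta)\prec\delta^{0.9},\qquad\|O'\|_2'\prec R^{-1/2}\delta^{0.8}+R^C\delta\prec\delta^{0.8}.
\]
Lemma \ref{lem:center} now completes the proof. \qed

\section{Proof of the universality at fixed energy}

We use the following criterion, which is a special case of \cite[Theorem 1.9]{BH}.

\begin{theorem}[Bourgade-Huang]\label{thm:BH}
Let $\beta\in\{1,2\}$ and $s(w)=s_N(w)=c_N+\sum_{i=1}^N(x_i-w)^{-1}$, where $c_N$ is a real number and the $x_i=x_{i,N}$ are real random variables. Suppose that for every $k\ge0$, uniformly for $w,w_1,\dots,w_k$ in compact subsets of $\C\setminus\R$,
\begin{equation}\label{loop}
\E\Big[\big(s(w)^2+1+(2-\beta)s'(w)\big)\prod_{l=1}^ks(w_l)+\frac2\beta\sum_{l=1}^k\partial_{w_l}\frac{s(w)-s(w_l)}{w-w_l}\prod_{l'\ne l}s(w_{l'})\Big]\to0 .
\end{equation}
Then $\sum_i\delta_{x_i}$ converges in distribution, for the vague topology, to $\mathrm{Sine}_\beta$.
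\end{theorem}

Throughout this section $\eta=\eta_*$, $t=1-\eta$ and $y=0$, so that $n=\delta^{-1}$. The matrix $H_t$ has the law of $\sqrt tH$.

\subsection{The local law}

Given $v\ge N^{-1+\varepsilon}$, take $\fc<\varepsilon/2$ and include $\zeta=E+\ii v$ in $\cZ$. Since $z_\zeta/\sqrt t=\zeta+O(\eta)$, Theorem \ref{thm:ren} and the resolvent identity give \eqref{locallaw}, with error $\delta^{0.7}+\eta/v$.

Next, \eqref{D} and (R1) show that $N^{-1}\sum_i(|\lambda_i-E|+N^{-1+\fc})^{-1}\prec1$. As this holds for every small $\fc$, we conclude that
\begin{equation}\label{micro}
\frac1N\sum_i\frac1{|\lambda_i-E|+N^{-1}}\prec1 .
\end{equation}

\subsection{The covariance on the microscopic scale}

We now fix $\fc$, and study $H_t=\sum_j\xi_jA_j$ near $\hat E=\sqrt tE$. Here $\xi=\xi(t)$. Let $m=m(E+\ii0)$ and $\rho=\Im m=\pi\varrho(E)$. Define
\[
G=\Big(H_t-\hat E-\frac w{N\rho}\Big)^{-1},\qquad s=s(w)=\frac{\tr G-\Re m}\rho,\qquad\Delta=G-G_0 .
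\]
Let $G^{(l)}$ be the resolvent that corresponds to $w_l$. By \eqref{micro} and (R1), we have $s\prec1$ and
\begin{equation}\label{trDelta}
\tr\Delta=\rho(s-\ii)+O_\prec(\delta^{0.7}).
\end{equation}
For a function $X$ of $H_t$, put $\nu(X)=n^{-1}\Tr|D^{-1}X|$. We have $D^{-1}\prec|G_0|^{-1}$, $|\Delta|\lesssim\eta|G||G_0|$ and $|G|\lesssim n|G_0|$. Together with \eqref{micro}, this gives
\begin{equation}\label{nubounds}
\nu(\Delta)+\nu(\Im G_0)\prec1,\qquad\nu(G^2)\prec N,\qquad\nu(|G_0|^2)\prec\eta^{-1}=\delta N .
\end{equation}

We regard the vector $\alpha$ in \eqref{alpha} as a function of $\xi$, and introduce the derivations
\[
\mathcal D=\hat E^{-1}\sum_j\xi_j\partial_{\xi_j},\qquad\nabla_j=\partial_{\xi_j}-\alpha_j\mathcal D .
\]
They satisfy $\nabla_jH_t=\At_j$, where $\At_j=\Ao_j-\alpha_j(H_t-\hat E)/\hat E$.

\begin{lemma}\label{lem:cov}
For any functions $X,Y$ of $H_t$,
\begin{align}
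\sum_j\tr(\Ao_jG_0\At_jX)&=m\tr X+O_\prec\big(\delta^{0.2}\nu(X)\big),\label{c1}\\
\sum_j\tr(\Ao_jX\At_jY)&=\tr X\tr Y+\frac{2-\beta}N\tr XY+O_\prec\big(\delta^{0.2}\nu(X)\nu(Y)\big),\label{c2}\\
\sum_j\tr(\Ao_jX)\tr(\At_jY)&=\frac2{\beta N^2}\tr XY+O_\prec\big(\delta^{0.2}N^{-1}\nu(X)\nu(Y)\big).\label{c3}
\end{align}
The same estimates hold with $\Ao_j$ and $\At_j$ exchanged, with $\Ao_j$ in place of $\At_j$, and with $(G_0^*,\bar m)$ in place of $(G_0,m)$.
\end{lemma}

\begin{proof}
By \eqref{D} and \eqref{alphabound}, the rescaled version of $\At_j-\Ao_j$ is $b_jZ$, where $|b|\prec K^{-1/2}$ and $\|Z\|\prec1$. For small $\fc$ we have $K^{-1/2}\le\delta^2$. Hence (R2) and (R3) remain true when one of the two factors $\Ao_j$ is replaced by $\At_j$.

Now \eqref{c1} follows by pairing $\sV(u_0)$ with $n^{-1}D^{-1}X$. The errors in \eqref{c2} and \eqref{c3} are
\[
n^{-1}\Tr\big(B[D^{-1}X]D^{-1}Y\big)\qquad\text{and}\qquad(nN)^{-1}\Tr\big(B\,(D^{-1}X\otimes(D^{-1}Y)^{\rm T})\big).
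\]
They are bounded by $n\|B\|\nu(X)\nu(Y)$ and $N^{-1}n\|B\|\nu(X)\nu(Y)$ respectively, and $n\|B\|\prec\delta^{0.2}$.
\end{proof}

\subsection{Loop equations: Proof of Theorem \ref{thm:main}}

Let $v_j=\tr\Ao_j\Delta$ and $F=\prod_ls(w_l)$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\E\sum_j\nabla_j(v_jF)=\E\Big[F\,v\cdot\Big(\frac\xi t-\frac{|\xi|^2/t-K}{\hat E}\,\alpha+\mathcal D\alpha\Big)\Big].
\end{equation}
All functions involved are polynomially bounded in $N$ and $|\xi|$, so estimates in the sense of $\prec$ pass to expectations. For any real derivation $\partial$,
\begin{equation}\label{dalpha}
\partial\alpha_j=-\frac{\Im\tr\big(\Ao_jG_0(\partial H_t)G_0\big)}{\tr\Im G_0}.
\end{equation}

\noindent{\it Step 1. The right side of \eqref{ibp}.} By \eqref{c3} and \eqref{nubounds}, $|v|\prec N^{-1/2}$. Since $\alpha\cdot\xi=\tr(H_t\Im G_0)/\tr\Im G_0=\hat E+O_\prec(\eta)$, we have
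\[
v\cdot\xi=\tr\big((H_t-\alpha\cdot\xi)\Delta\big)\prec\eta .
\]
By \eqref{alphabound},
\[
(|\xi|^2/t-K)\,v\cdot\alpha\prec K^{1/2}N^{-1/2}(K\eta)^{-1/2}=\delta^{1/2}.
\]
Finally, \eqref{dalpha}, \eqref{c3} and \eqref{nubounds} give $|\mathcal D\alpha|^2\prec N^{-2}\eta^{-3}+\delta^2N\lesssim\delta^2N$, so that $v\cdot\mathcal D\alpha\prec\delta$. Hence the right side of \eqref{ibp} tends to zero.

\medskip\noindent{\it Step 2. The divergence of $v$.} We have
$\Im(G_0\At_jG_0)=(\Im G_0)\At_jG_0+G_0^*\At_j\Im G_0$. By \eqref{dalpha} and \eqref{c1},
\[
\sum_j\nabla_j\alpha_j=-2\Re m+O_\prec(\delta^{0.2}).
\]
Moreover $-\nabla_j\Delta=G_0\At_j\Delta+\Delta\At_jG_0+\Delta\At_j\Delta$. Using \eqref{c1}, \eqref{c2} and \eqref{trDelta}, we obtain
\begin{align*}
-\sum_j\nabla_jv_j&=2(m-\Re m)\tr\Delta+(\tr\Delta)^2+\frac{2-\beta}N\tr\Delta^2+O_\prec(\delta^{0.2})\\
&=\rho^2\big(s^2+1+(2-\beta)s'\big)+O_\prec(\delta^{0.2}).
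\end{align*}
Here we also used $N^{-1}\tr\Delta^2=N^{-1}\tr G^2+O_\prec(\delta)$.

\medskip\noindent{\it Step 3. The derivative of $F$.} By \eqref{c3} and \eqref{nubounds},
\[
-\sum_jv_j\nabla_js(w_l)=\frac2{\beta\rho N^2}\tr\Delta(G^{(l)})^2+O_\prec(\delta^{0.2})=\frac{2\rho^2}\beta\,\partial_{w_l}\frac{s(w)-s(w_l)}{w-w_l}+O_\prec(\delta^{0.2}).
\]
In the last equality we replaced $\Delta$ by $G$, with an error $O_\prec(\delta)$, and used the resolvent identity.

\medskip
These three steps prove \eqref{loop}. The poles of $s$ are distributed as the points $\sqrt tN\rho(\lambda_i-E)$, and $t\to1$. Theorem \ref{thm:BH} thus gives the convergence in distribution.

It remains to treat the correlation functions. For an integer $r\ge2$, apply \eqref{loop} with $w=\ii$, with $r-2$ of the $w_l$ equal to $\ii$, and with $r$ of them equal to $-\ii$. Both $s'(\ii)$ and the derivatives of the difference quotients are bounded by $\Im s(\ii)$. Therefore
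\[
\E|s(\ii)|^{2r}\le C_r\big(1+\E|s(\ii)|^{2r-1}\big),
\]
and all moments of $s(\ii)$ are bounded. The number of points in a bounded interval is $O(\Im s(\ii))$. By uniform integrability, the correlation functions converge vaguely. \qed

\section{Macroscopic estimates}\label{sec:macro}

We prove Proposition \ref{prop:init}. Put $\vartheta=N^{-\fa}$. We call a quantity {\it negligible} if it is $O_\prec(\delta^{-C}\vartheta^c)$ with absolute constants $C,c>0$. For small $\fc$, every negligible quantity below is $O_\prec(\delta^3)$. By \eqref{K}, $1/K$ and $1/N$ are negligible.

\subsection{The self-energy}

The next proof is an approximate version of the Fock space representation of a semicircular element \cite{VDN}.

\begin{lemma}\label{lem:fock}
For $y=0$ and uniformly in $0\le t\le1-\delta^2$, we have $\|T[G_\zeta]\|+\|S[G_\zeta]-m(\zeta)\|\prec\vartheta^{1/2}$.
\end{lemma}

\begin{proof}
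On the Gaussian $L^2$ space, write $g_j=b_j+b_j^*$ with $b_j=\partial/\partial g_j$. Multiplication by $H$ on $\C^N\otimes L^2$ is then $\mathbf b+\mathbf b^*$, where $\mathbf b=\sum_jA_j\otimes b_j$. Let $\mathbf e$ be the isometry $\psi\mapsto(A_j\psi)_{j\le K}$. Let $\mathcal F_M$ be the space of vector-valued polynomials of degree at most $M=\lfloor\vartheta^{-1/20}\rfloor$. On this space $\sum_i\|b_i\psi\|^2\le M\|\psi\|^2$. Since
\[
\mathbf b\mathbf b^*-1=\sum_{i,j}b_j^*A_iA_jb_i,\qquad(\mathbf{be}\psi)_j=\sum_iA_iA_jb_i\psi,
\]
condition (ii) gives, on $\mathcal F_M$,
\begin{equation}\label{cuntz}
\|\mathbf b\mathbf b^*-1\|\le M\vartheta,\qquad\|\mathbf{be}\|+\|\mathbf e^*\mathbf b^*\|\lesssim M^{1/2}\vartheta .
\end{equation}

Define the Chebyshev polynomials $U_0=1$, $U_1=H$, $U_{k+1}=HU_k-U_{k-1}$. Put $Q_k=\sum_{i=0}^k(\mathbf b^*)^i\mathbf b^{k-i}$. Then $HQ_k=Q_{k+1}+\mathbf b\mathbf b^*Q_{k-1}$, and hence
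\[
U_k-Q_k=\sum_{i=0}^{k-2}U_{k-2-i}(\mathbf b\mathbf b^*-1)Q_i .
\]
On $\mathcal F_{M-k}$ we have $\|Q_k\|\le2(k+1)$. By induction on $k$, it follows that $\|U_k\|\le3(k+1)$ and $\|U_k-Q_k\|\lesssim M^4\vartheta$ on this space.

Multiplication by $S[U_k]$ is $\mathbf e^*U_k\mathbf e$. Multiplication by $T[U_k]$ has the same form, with $\mathbf e$ and $\mathbf e^*$ acting on different copies of $\C^K$. For $k\ge1$, every term of $Q_k$ begins with $\mathbf b^*$ or ends with $\mathbf b$. By \eqref{cuntz}, both multiplication operators therefore have norm $O(M^4\vartheta)$ on $\mathcal F_{M-k}$.

For $k\le k_0=\lfloor\sqrt M\rfloor$, we may apply these operators any fixed number of times to constant vectors. This bounds all moments of the corresponding Hermitian random matrices, and gives
\[
\|U_k\|\prec k,\qquad\|S[U_k]\|+\|T[U_k]\|\prec M^4\vartheta,\qquad1\le k\le k_0 .
\]
Let $r=-\sqrt t\,m(\zeta)$. Since $z_\zeta=-1/m(\zeta)-tm(\zeta)$, the resolvent $G=(\sqrt tH-z_\zeta)^{-1}$ satisfies
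\[
G=m(\zeta)\sum_{k<k_0}r^kU_k+r^{k_0}G\,(U_{k_0}-rU_{k_0-1}).
\]
We have $|r|^{k_0}\le e^{-\delta^2k_0/2}$, which is smaller than any power of $N$ if $\fc$ is small. This proves the claim for fixed $t$. Uniformity in $t$ follows from a union bound over a fine grid and the continuity of $H_t$.
\end{proof}

\subsection{The covariance}

\begin{lemma}\label{lem:ric}
Let $(\Sigma,\mathbf G)$ be either $(\sum_jA_j\otimes\bar A_j,\ G_\zeta\otimes G_{\zeta'}^{\rm T})$ or $(\sum_jA_j\otimes A_j,\ G_\zeta\otimes G_{\zeta'})$. Let $P$ be the spectral projection of $|\Sigma|$ on $[\vartheta^{1/4},1]$, and let $\mu=m(\zeta)m(\zeta')$. For $y=0$ and $t\le1-\delta^2$, the norm of
\[
P\mathbf GP-\mu(1-t\mu\Sigma)^{-1}P
\]
is negligible.
\end{lemma}

\begin{proof}
We have $G_\zeta=m(\zeta)$ at $t=0$, and
\[
\rd G_\zeta=-\sum_kG_\zeta A_kG_\zeta\,\rd\xi_k+G_\zeta(S[G_\zeta]-m(\zeta))G_\zeta\,\rd t .
\]
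Note that $\|G_\zeta\|\lesssim\delta^{-2}$, $\|\Sigma\|\le1$ and $\|\Sigma-P\Sigma P\|\le\vartheta^{1/4}$. By Lemma \ref{lem:fock}, the drift of $Y=P\mathbf GP$ is $Y\Sigma Y$, up to a negligible error.

The block column $(\Sigma(G_\zeta A_k\otimes1))_k$ is the product of $T[G_\zeta]\otimes1$ and an isometry. Hence the block column $(P(G_\zeta A_k\otimes1))_k$ has norm $O_\prec(\vartheta^{1/4})$. The same holds for the block row $((A_kG_\zeta\otimes1)P)_k$, and for the second tensor factor. By Lemma \ref{lem:mart}, the martingale part of $Y$ is negligible.

The equation $\dot Y=Y\Sigma Y$ with $Y(0)=\mu P$ has the solution $\mu(1-t\mu\Sigma)^{-1}P$, whose norm is at most $(1-t)^{-1}$. As long as the difference from this solution is at most one, Gronwall's inequality amplifies the errors by at most $C(1-t)^{-2}\le C\delta^{-4}$. The claim follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:init}]
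Let $\eta=\delta^2$. A shift $|y|\lesssim K^{-1/4}$ changes the resolvents by a negligible amount. So the errors in Lemmas \ref{lem:fock} and \ref{lem:ric} remain negligible for such $y$. By Lemma \ref{lem:center}, it suffices to check (R1)--(R6) with $\alpha=0$.

Since $\tr S[X]=\tr X$, Lemma \ref{lem:fock} shows that $\tr G_\zeta-m(\zeta)$ and the quantities in (R2) and (R6) are negligible. It also gives $\|a\|_2^2=\tr(DS[D])\prec1$. The bound on $\Gamma$ shows that $\av a$ is negligible. The quantity in (R4) is negligible as well, because $N^{-2}\|S\|_\HS^2=\|\Gamma\|_\HS^2\le\|\Gamma\|$.

Let $\Omega$ be the unit vector of $\C^N\otimes\C^N$ that corresponds to the identity matrix, so that $S\Omega=\Omega$. If $\zeta,\zeta'$ are on the same side, then $|1-t\mu|\gtrsim1$, because $|E|\le2-\kappa$. By Lemma \ref{lem:ric}, $\tr G_\zeta G_{\zeta'}=\langle\Omega,\mathbf G\Omega\rangle\prec1$. This completes the proof of (R1).

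Since $|E|\ge\kappa$, the number $\mu$ stays away from $-1$ for all $\zeta,\zeta'$. Therefore $|1-t\mu x|\gtrsim1$ for $x\in[-1,1-\kappa]$. Take $\Sigma=S$ and $P^\circ=P-\Omega\Omega^*$. Condition (iii) and Lemma \ref{lem:ric} give $\|P^\circ(D\otimes\bar D)P^\circ\|\prec1$. Hence
\[
\|\Phi^\circ\|=\eta\,\big\|(D\otimes\bar D)^{1/2}(S-\Omega\Omega^*)(D\otimes\bar D)^{1/2}\big\|\le\eta\|P^\circ(D\otimes\bar D)P^\circ\|+\eta\vartheta^{1/4}\|D\|^2\prec\delta^2 .
\]
The difference $B-\Phi^\circ$ is negligible. For $\beta=2$, the same argument with condition (iv) gives $\|\cC\|\prec\delta^2$. This proves (R3).
\end{proof}

\appendix
\section{Many-body models}\label{app}

We prove Corollary \ref{cor} by checking Definition \ref{def:model}.

In (a) and (b) we have $A_j=K^{-1/2}P_j$, where the $P_j$ are Hermitian unitaries and $\|\Gamma\|\le2/K$. Every Majorana or Pauli string $P$ satisfies $P_jPP_j=\pm P$. Denote by $\chi(P)$ the average of this sign over $j$, so that $S[P]=\chi(P)P$. Write $P_iP_j=\epsilon_{ij}P_jP_i$. Then $T[1]$ is unitarily equivalent to $K^{-1}(\epsilon_{ij})\otimes1$. Bounding the norm by the trace of the fourth power, we get
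\begin{equation}\label{sign}
\|T[1]\|^4\le K^{-2}\sum_{i,j}\chi(P_iP_j)^2 .
\end{equation}

\medskip\noindent{\it (a) The SYK model.} Here $N=2^{L/2-1}$. For a string with index set $I$, we have $\chi=\E(-1)^{|I\cap Q|}$, where $Q$ is a uniform set of size $q$. Form $w=\min(|I|,L-|I|)$ disjoint pairs, each consisting of a point of $I$ and a point outside $I$. If $Q$ contains exactly one point of some pair, exchanging the points of the first such pair reverses the sign. So $|\chi|$ is at most the probability that $Q$ splits no pair. With $c_0=2\alpha(1-\alpha)$, this gives for $w\ge1$
\[
|\chi|\le\min\big(1-c_0,\ (L+1)(1-c_0)^w\big).
\]
For the second bound, view $Q$ as a set of independent samples with density $q/L$, conditioned on an event of probability at least $1/(L+1)$.

The traceless operators on a parity sector are spanned by the even strings with $w\ge1$, which gives (iii). For all but an exponentially small fraction of the pairs $(i,j)$, the string $P_iP_j$ has $w\ge c_0L/2$. So \eqref{sign} gives (ii).

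There is an antiunitary map that commutes with all even strings \cite{YLX}. If $L\equiv0\pmod8$, it preserves the sectors and has square one, so the $A_j$ are real in a suitable basis. If $L\equiv2,6\pmod8$, it exchanges the sectors. Then $\sum_jA_j\otimes A_j$ is unitarily equivalent to the action of $S$ on the maps from one sector to the other. These are spanned by odd strings, for which $|\chi|\le1-c_0$. This gives (iv).

\medskip\noindent{\it (b) The quantum spin glass.} Here $N=2^L$. For a Pauli string with support $I$, we have $\chi=\E(-1/3)^{|I\cap Q|}$, where $Q$ is a uniform set of size $k$. Hence, for $I\neq\emptyset$,
\[
-\tfrac13\le\chi\le1-\tfrac89\alpha,\qquad|\chi|\le\Big(1-\frac{2|I|}{3L}\Big)^k .
\]
The last bound is Hoeffding's comparison with sampling with replacement. The first bound gives (iii). For all but a fraction $e^{-ck}$ of the pairs $(i,j)$, the string $P_iP_j$ has weight at least $k/2$. So \eqref{sign} gives (ii).

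Let $\Theta$ be complex conjugation followed by $\sigma_y^{\otimes L}$. Then $\Theta P_j\Theta^{-1}=(-1)^kP_j$ and $\Theta^2=(-1)^L$. If $k$ and $L$ are even, the $A_j$ are real in a suitable basis. If $k$ is odd, $\sum_jA_j\otimes A_j$ is unitarily equivalent to $-S$, and $-S\le1/3$. This gives (iv).

\medskip\noindent{\it (c) The central spin model.} Here $N=d^{L+1}$. Let $(e_r)_{r\le d^2}$ be Hermitian $d\times d$ matrices with $\Tr e_re_{r'}=d^{-1}\mathbf 1_{r=r'}$. The $A_j$ are the $K=Ld^4$ matrices $L^{-1/2}e_r^{(0)}e_{r'}^{(x)}$. They satisfy $\sum_jA_j^2=1$ and $\|\Gamma\|\le L/K$.

For the family $(e_r)$, the block matrix $T[1]$ is unitarily equivalent to $d^{-1}$ times a permutation of the factors of $(\C^d)^{\otimes3}$. Split the matrix $T[1]$ of the full model into $L\times L$ blocks, according to the outer sites. Each block is $L^{-1}$ times the tensor product of the preceding matrix, at the site $0$, with a contraction. Hence $\|T[1]\|\le d^{-1}$, which is (ii).

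The operator $S$ is the average over $x$ of the normalized partial traces over the sites $\{0,x\}$. These are commuting orthogonal projections whose common range consists of the scalars. So (iii) holds with gap $1/L$. Finally, $\sum_jA_j\otimes A_j$ is $d^{-2}$ times an average of swap operators, which gives (iv). \qed

\end{document}
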